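\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Art}{Art}
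\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title{Structure theorem for mod $p^m$ one-forms on Picard modular varieties, and torsion in first homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma(N)\subset \SU(n,1)$, $n\ge2$, be a principal congruence subgroup of a Picard modular group, where $N$ is divisible by the bad primes. Let $p$ be a prime not dividing the order of $\SL_2(\Z/N\Z)$. We prove that every holomorphic $1$-form mod $p^m$ on the compactified ball quotient is congruent to a linear combination of theta series of the same level. We deduce that the abelianization of $\Gamma(N)$ has no $p$-torsion. In particular, only finitely many primes, all explicit, occur in the torsion of the groups $H_1(\Gamma(N^j),\Z)$, $j\ge1$.
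\end{abstract}

\section{Introduction}
By Freitag's theory \cite{Fr}, a Siegel modular form of small weight is singular, and a singular form is a combination of theta series. B\"ocherer and Kikuta \cite{BK} asked whether the second statement survives modulo $p^m$. They proved that it does when the degree is at least twice the $p$-rank and $p$ is not small; see also \cite{BK2}. Behind their question lies a general one: if a space of modular forms consists of theta series over $\C$, can anything new appear in it modulo $p$?

This question has topological content when the forms are differential forms. The basic example is given by the $1$-forms on Picard modular varieties, the noncompact congruence quotients of the complex ball of dimension $n\ge2$. Over $\C$ the following is known.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item Theta series give nonzero holomorphic $1$-forms on suitable ball quotients (Kazhdan \cite{Kaz}, Shimura \cite{Sh}).
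\item They give all such forms, and the Albanese variety has complex multiplication (Gelbart--Rogawski \cite{GR} and Murty--Ramakrishnan \cite{MR} for $n=2$; Bergeron--Millson--Moeglin \cite{BMM} and Liu \cite{Liu} in higher dimension).
\end{itemize}
These theorems describe $H_1(\Gamma,\Z)\otimes\Q$. Their proofs use the spectral theory of automorphic forms and say nothing on torsion.

The torsion in the cohomology of unitary Shimura varieties has been studied by Helm \cite{He}, Lan--Suh \cite{LS}, Emerton--Gee \cite{EG}, Boyer \cite{Bo}, Caraiani--Scholze \cite{CS}, Koshikawa \cite{Ko} and Hamann--Lee \cite{HL}, among others. Their vanishing theorems require regular coefficients, or a localization at a generic or non-Eisenstein ideal of the Hecke algebra. Such a localization discards the theta series together with every class congruent to them. Apart from computations such as Yasaki's \cite{Ya}, we know of no result that identifies the primes which can divide the torsion of $H_1(\Gamma,\Z)$, even for $n=2$. For the Bianchi groups, which are also lattices of real rank one, very large torsion primes occur \cite{Se}.

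Here we answer both questions for the principal congruence subgroup $\Gamma(N)$ and all primes $p\nmid|\SL_2(\Z/N\Z)|$. The results are the following.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item Every $1$-form mod $p^m$ is congruent to a linear combination of theta series of level $N$ (Theorem \ref{Thm:theta}).
\item The group $H_1(\Gamma(N),\Z)$ has no $p$-torsion (Theorem \ref{Thm:tors}).
\item The N\'eron--Severi group has no $p$-torsion, and the Picard scheme in characteristic $p$ is reduced (Corollary \ref{Cor:Pic}).
\end{itemize}
The condition on $p$ does not depend on $n$, and nothing is localized.

The proof has the two steps of Freitag's theory. We first show that $1$-forms mod $p$ are singular, in the sense that their Fourier--Jacobi coefficients are supported on norms. We then build theta series with the same coefficients. The main new tool is a congruence relation of degree two on $H^1$, whereas the usual relation has degree $n+1$. We prove it on the locus in characteristic $\ell$ where the relevant $\ell$-divisible group has \'etale rank at most one, and spread it to the whole variety by a Lefschetz argument.

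Several ideas are borrowed. The stratification by \'etale rank is that of Harris--Taylor \cite{HT}. The use of the congruence subgroup property goes back to Ihara \cite{Ih}. Recovering theta series from a Hecke recursion is the method of Serre--Stark \cite{SS}, and recursions for Fourier--Jacobi coefficients on the ball were first studied by Shintani (see \cite{GR}). We do not use the results of \cite{GR,BMM,Liu} on $H^1$.

Section \ref{Sec:2} contains notation and known facts, and Section \ref{Sec:3} states the results. Section \ref{Sec:4} proves the congruence relation. From it we determine the Galois action on $H^1$ in Section \ref{Sec:5} and the Fourier--Jacobi coefficients in Section \ref{Sec:6}. Section \ref{Sec:7} proves the structure theorem mod $p$, and Section \ref{Sec:8} passes to $p^m$ and to torsion. Two auxiliary statements are proved in the appendices.

\section{Preliminaries}
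\label{Sec:2}
\subsection{Picard modular groups}
Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\OO$, discriminant $D$ and quadratic character $\eta$. We put $\delta=\sqrt D\in i\mathbb R_{>0}$ and $\e(x)=e^{2\pi ix}$. Let $(V,\langle\,,\rangle)$ be a hermitian space over $K$ of signature $(n,1)$, $n\ge2$, the form being linear in the first variable. Let $L\subset V$ be an $\OO$-lattice contained in its dual $L^\vee$. We put $G=\SU(V)$ and $\tG={\rm GU}(V)$.

Throughout, $N\ge4$ is an even integer divisible by every prime factor of $D\,[L^\vee:L]$, and $p$ is a prime with $p\nmid6N$. We put
\[\Gamma(N)=\ker\bigl(\SU(L)\to{\rm Aut}(L/NL)\bigr).\]
Every congruence subgroup of $G(\Q)$ contains such a group. We write $\Q_N=\prod_{r\mid N}\Q_r$, and define $K_N$, $\OO_N$ similarly.

The space $V$ is isotropic. Choose an isotropic vector $e$ with $L\cap Ke=\fa e$ and $\fa$ prime to $Np$. Replacing $(L,\langle\,,\rangle)$ by $(\fa^{-1}L,\Nm(\fa)\langle\,,\rangle)$ changes none of our groups. Since $L[1/N]$ is unimodular, we may therefore assume that
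\[L[1/N]=\OO[1/N]e\oplus L_0\oplus\OO[1/N]f,\qquad \langle f,f\rangle=0,\quad\langle e,f\rangle=\delta,\]
where $L_0$ is orthogonal to $e$ and $f$. The space $V_0=KL_0$ is positive definite. The ball is
\[\B=\{z=(\tau,w)\in\C\times(V_0\otimes_K\C)\mid 2|\delta|\,{\rm Im}\,\tau>\langle w,w\rangle\},\]
where $z$ stands for the negative vector $\tau e+w+f$.

The group $\SL_2$ of $\Q e\oplus\Q f$ is a subgroup of $G$. We denote by $\uu(y)$ its element $e\mapsto e$, $f\mapsto f+ye$. We also use the unipotent elements $\nn(\mu)\in G$ for $\mu\in V_0$, and the similitudes $\mm(b)=\diag(b\bar b,b,1)$ for $b\in K^\times$, written with respect to $Ke\oplus V_0\oplus Kf$. They act by
\begin{align*}
\uu(y)z&=(\tau+y,w),\qquad \mm(b)z=(b\bar b\tau,bw),\\
\nn(\mu)z&=\bigl(\tau-\delta^{-1}(\langle w,\mu\rangle+\tfrac12\langle\mu,\mu\rangle),\,w+\mu\bigr).
\end{align*}
The same symbols are used with local or adelic arguments.

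\subsection{Picard modular varieties}
The facts recalled in this subsection and the next are in Lan \cite{Lan1,Lan2}. An explicit account for $n=2$ is given by de Shalit--Goren \cite{dSG}.

For a neat compact open subgroup $U\subset\tG(\A_f)$, let $Y_U$ be the moduli scheme over $K$ of polarized abelian varieties with $\OO$-action and level structure such that
\[Y_U(\C)=\tG(\Q)\backslash\B\times\tG(\A_f)/U.\]
The abelian variety at $[z,g]$ has period lattice $V\cap g\widehat L$ and Lie algebra
\begin{equation}\label{Eq:Lie}
\Lie_z=\bigl((V\otimes_K\C)/\C z\bigr)\oplus(\C z)^\vee ,
\end{equation}
into which $V$ maps by $v\mapsto(v,\langle\,\cdot\,,v\rangle)$. Thus $\OO$ acts $n$ times through the inclusion and once through its conjugate.

We call $U$ \emph{good at} a prime $v\nmid N$ if $U=U_vU^v$ with $U_v$ the stabilizer of $L_v$. Then $Y_U$ extends to a smooth moduli scheme over $\OO\otimes\Z_{(v)}$. It has a canonical smooth projective toroidal compactification $X_U$. It also has a projective minimal compactification $Y_U^*$ with finitely many cusps, on which the determinant $\omega$ of the Hodge bundle is ample. The maps $[z,h]\mapsto[z,hg]$ with $g_v=1$ extend to the models $X_U$.

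All levels below are good at $p$. We write $U(M)$ for the principal congruence subgroup of level $M$. Put $\F=\overline\F_p$ and $\W=W(\F)$. There are two embeddings $\iota:\OO\to\W$. We fix one, together with an embedding $\W\subset\C$ extending $\OO\subset\C$, and regard $X_U$ as a scheme over $\W$. Let $X_U^0$ be the connected component containing the points $[z,1]$. Then
\[X(N):=X_{U(N)}^0\]
compactifies $\Gamma(N)\backslash\B$. Each other component of $X_{U(N)}$ is the variety $X(N)$ of a lattice $V\cap g\widehat L$ with $g_p=1$. After a rescaling of the form, this lattice satisfies the same hypotheses as $L$.

For a form or a cohomology class $\alpha$ and $g\in\tG(\A_f^p)$, let $\alpha|g$ be the pullback by $[z,h]\mapsto[z,hg^{-1}]$. This is a right action on the direct limit over all levels. Let $\alpha^0$ be the restriction to $X_U^0$. For $\gamma\in\tG(\Q)\cap U_p$ we have $(\alpha|\gamma)^0=\gamma^*\alpha^0$. For a positive integer $a$ prime to $Np$, we denote by $[a]$ the action of the scalar id\`ele equal to $a$ outside $Np$ and to $1$ at $Np$.

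We put $H(U)=H^1(X_{U,\overline K},\F_p)$. Then
\begin{equation}\label{Eq:open}
H(U)=H^1(Y_U(\C),\F_p).
\end{equation}
Indeed, a loop around a boundary divisor generates the center of the unipotent stabilizer of the cusp. As $L_p$ is self-dual, the commutator subgroup of this stabilizer has index prime to $p$ in the center. So every homomorphism to $\F_p$ kills the loop.

\subsection{Fourier--Jacobi expansions}
For rational $t>0$, let $\mathcal T_t$ be the space of holomorphic functions $\vartheta$ on $V_0\otimes_K\C$ such that
\begin{equation}\label{Eq:per}
\vartheta(w+\mu)=\vartheta(w)\,\e\bigl(t\delta^{-1}(\langle w,\mu\rangle+\tfrac12\langle\mu,\mu\rangle)\bigr)
\end{equation}
for all $\mu$ in some lattice of $V_0$. A holomorphic $1$-form on $X_U(\C)$ has an expansion
\[\alpha^0=\sum_{t\ge0}\Bigl(a_t(\alpha)\frac{dq}q+b_t(\alpha)\Bigr)q^t,\qquad q^t=\e(t\tau),\]
where $a_0(\alpha)=0$, $a_t(\alpha)\in\mathcal T_t$, and $b_t(\alpha)$ is a $1$-form in $w$. The indices $t$ lie in a subgroup of $\Q$ generated by a $p$-adic unit. We write $p\nmid t$ if $t$ is a $p$-adic unit.

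This expansion is algebraic. The boundary component $B$ of $X_U^0$ at the cusp $Ke$ is an abelian scheme over $\W$ with origin $w=0$. The formal functions along $B$ are the series $\sum\vartheta_tq^t$ with $\vartheta_t\in H^0(B,\mathcal L_t)$, where the line bundle $\mathcal L_t$ is ample for $t>0$. Contraction with $q\,\partial/\partial q$ defines $a_t(\alpha)$ over every $\W$-algebra. The elements $\uu(y)$, $\nn(\mu)$, $\mm(b)$ of $\tG(\Q)\cap U_p$ act on the expansions by the same substitutions as over $\C$.

We call $\vartheta\in\mathcal T_t$ \emph{integral} if it lies in $H^0(B,\mathcal L_t)$. This does not depend on the level, since the transition maps between the $B$ are isogenies of degree prime to $p$. By ampleness, every element of $H^0(B_\F,\mathcal L_t)$ lifts to an integral theta function of the same level.

Let $\rho(\alpha)$ be the restriction of $\alpha^0$ to the modular curve $w=0$. The map $\rho$ commutes with $\SL_2(\A_f^p)$. For suitable $M$, prime to $p$ and to any given prime at which $U$ is good, $\tau\mapsto(M\tau,0)$ defines a morphism
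\begin{equation}\label{Eq:j}
j:X_1(M^2)\longrightarrow X_U .
\end{equation}
Up to an isogeny of degree prime to $p$, it sends an elliptic curve $E$ to $(E\otimes\OO)\times E_0^{n-1}$, where $E_0$ has complex multiplication by $\OO$. So $j$ is defined over an abelian extension of $K$ unramified above $p$, and it extends over $\W$.

By the Kodaira--Spencer isomorphism, the pullback by $j$ of the logarithmic cotangent bundle is the sum of the bundle of weight two and $n-1$ copies of the bundle of weight one. Thus $\alpha$ gives the modular form $\rho(\alpha)$ of weight two, and $n-1$ forms of weight one whose $q$-expansions are the components of $\sum b_t(\alpha)(0)q^t$.

Replacing $\alpha$ by $\alpha|\nn(\mu)$, $\mu\in V_0\otimes\Q_N$, amounts to evaluating the coefficients at the $N$-power torsion points of $B$. These points are Zariski dense in $B_\F$. Hence, for a form over $\F$,
\begin{equation}\label{Eq:dense}
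a_t(\alpha)=0\iff\text{no }\rho(\alpha|\nn(\mu)),\ \mu\in V_0\otimes\Q_N,\text{ has a term in }q^t.
\end{equation}

\subsection{Comparison of cohomology theories}
Let $I$ be the absolute Galois group of $\W[1/p]$. For a smooth projective scheme $X$ over $\W$, let $H(X)$ be the $H^1$ of its geometric generic fibre with coefficients in $\F_p$. Recall that $p\ge5$.

\begin{Thm}[\cite{FL,FM,Br}; \cite{Fo,Ray} for (3)]\label{Thm:FL}
\ 
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item Global $1$-forms on $X_\F$ are closed, and $\dim H(X)=h^{1,0}(X_\F)+h^{0,1}(X_\F)$.
\item Every $I$-linear map $H(X)\to H(X')$ induces an $\F$-linear map $H^0(X_\F,\Omega^1)\to H^0(X'_\F,\Omega^1)$. This assignment respects sums and composition, and takes the pullback by a $\W$-morphism to the pullback by that morphism.
\item The upper ramification groups $I^u$, $u>1/(p-1)$, act trivially on $H(X)$. Each character of $I$ in $H(X)\otimes\F$ is the inverse of a product of distinct fundamental characters of one level.
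\end{enumerate}
\end{Thm}
Part (2) expresses the full faithfulness of the Fontaine--Laffaille functor. Part (1) gives the following form of the $q$-expansion principle.

\begin{Lem}\label{Lem:inj}
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item A $1$-form $\alpha$ on $X^0_{U,\F}$ with $a_t(\alpha)=0$ for all $p\nmid t$ is zero.
\item A $1$-form on $X^0_{U,\C}$ whose coefficients $a_t$, $p\nmid t$, are integral is defined over $\W$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For $p\ge5$, an elliptic modular form mod $p$ of weight one or two killed by $q\,d/dq$ is zero (Katz \cite{Ka}). Hence all $\rho(\alpha|\nn(\mu))$ vanish, and $a_t(\alpha)=0$ for every $t$ by (\ref{Eq:dense}). Now $d\alpha=0$ gives $t\,b_t(\alpha)=0$. So the forms of weight one attached to the $\alpha|\nn(\mu)$ vanish as well, and by density $b_t(\alpha)=0$ for every $t$. As $X^0_{U,\F}$ is integral, $\alpha=0$.

(2) By (1), finitely many $a_t$ with $p\nmid t$ give a map on the finite free $\W$-module $H^0(X_U^0,\Omega^1)$ which is injective mod $p$. Such a map has a $\W$-linear left inverse.
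\end{proof}

\subsection{Theta series}
Let $\mathcal S_t=\mathcal S(\A_{K,f})\otimes\mathcal T_t$, where $\mathcal S$ denotes Schwartz functions. We regard $\varphi\in\mathcal S_t$ as a function $x\mapsto\varphi_x$ from $K$ to $\mathcal T_t$. Its \emph{theta series} is the $1$-form
\begin{equation}\label{Eq:theta}
\alpha_\varphi=\sum_{x\in K}\Bigl(\bar x\,\varphi_x(xw)\frac{dq}q+\frac1t\sum_i(\partial_i\varphi_x)(xw)\,dw_i\Bigr)q^{t\Nm(x)}.
\end{equation}

Let $\fc\subset\OO$ be an ideal prime to $Np$, and let $t\in\Nm(\fc)\,\Z[1/N]^\times$ be positive. We say that $\varphi$ is \emph{of type} $(t,\fc)$ if both of the following hold.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item It is the product of a $\mathcal T_t$-valued Schwartz function on $K_N$ and the characteristic functions of $\fc^{-1}\OO_r$, $r\nmid N$.
\item Its values satisfy (\ref{Eq:per}) on a lattice $\Lambda$ with $\Lambda[1/N]=\fc^{-1}L_0$.
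\end{itemize}
The next proposition is a form of the construction of Kazhdan and Shimura. We verify it for the series (\ref{Eq:theta}) in Appendix B.

\begin{Prop}\label{Prop:Weil}
The Weil representation of $G(\A_f)$ on $\mathcal S_t$ has the following properties.
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item The map $\varphi\mapsto\alpha_\varphi$ is equivariant. If $U\cap G(\A_f)$ fixes $\varphi$, then $\alpha_\varphi$ is a holomorphic $1$-form on $X_U^0(\C)$.
\item The group $\SL_2(\Q_r)$ acts only on the factor $\mathcal S(K_r)$, by the Weil representation of the binary form $t\Nm$ for an additive character of conductor $\Z_r$.
\item If $\varphi$ is of type $(t,\fc)$, then it is fixed by $\SU(L_r)$ for all $r\nmid N$.
\end{enumerate}
\end{Prop}

\section{Results}
\label{Sec:3}
We keep the hypotheses on $K$, $L$, $N$ and $n\ge2$. The condition $p\nmid|\SL_2(\Z/N\Z)|$ means that $p\nmid r(r^2-1)$ for all primes $r\mid N$. It implies $p\nmid6N$.

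\begin{Thm}\label{Thm:theta}
Suppose that $p\nmid|\SL_2(\Z/N\Z)|$ and let $m\ge1$. Then
\[H^0(X(N)_{\W/p^m},\Omega^1)\]
is a free $\W/p^m$-module. It has a basis consisting of reductions of theta series $\alpha_\varphi$ which are invariant under $\Gamma(N)$ and defined over $\W$.
\end{Thm}

\begin{Thm}\label{Thm:tors}
Suppose that $p\nmid|\SL_2(\Z/N\Z)|$. Then $H_1(\Gamma(N),\Z)$ has no $p$-torsion. The same holds for every group $\Gamma$ containing $\Gamma(N)$ with finite index prime to $p$.
\end{Thm}

\begin{Cor}\label{Cor:Pic}
Under the same hypothesis, the N\'eron--Severi group of $X(N)_\C$ has no $p$-torsion. The numbers $h^{1,0}$ and $h^{0,1}$ are the same for $X(N)_\F$ and $X(N)_\C$, and the Picard scheme of $X(N)_\F$ is reduced.
\end{Cor}

\begin{Rem}\rm
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item Let $K=\Q(i)$ or $\Q(\sqrt{-3})$ and let $L$ be unimodular. For all $n\ge2$ and $j\ge1$, the torsion subgroup of $H_1(\Gamma(6^j),\Z)$ has order $2^a3^b$.
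\item The condition $p\nmid r^2-1$ enters only in Subsection \ref{Sub:bad}. We do not know whether it can be dropped.
\item We need a cusp, so compact ball quotients are not covered. We also make no claim on the remaining Siegel cases of the conjectures in \cite{BK}.
\end{enumerate}
\end{Rem}

\section{Refinement of the Eichler--Shimura relation}
\label{Sec:4}
In this section $U=U(N^j)$, and $\ell\nmid Np$ is a prime which splits as $\ell\OO=\fl\bar\fl$. Let $F\in\Gal(\overline K/K)$ be any geometric Frobenius element at $\fl$.

We have $\tG(\Q_\ell)=\GL(V_{\bar\fl})\times\Q_\ell^\times$, the second coordinate being the similitude factor. For a lattice $\Lambda=hL_{\bar\fl}$ of $V_{\bar\fl}$ and $\alpha\in H(U)$, we put
\[\alpha_\Lambda=\alpha|(h,\det h)^{-1}.\]
This class lies in the direct limit of the $H(U'_\ell U^\ell)$ and depends only on $\Lambda$.

\begin{Thm}\label{Thm:ES}
Let $\Lambda_0\subset\Lambda_2$ be lattices of $V_{\bar\fl}$ with $\Lambda_2/\Lambda_0\cong\F_\ell^2$. For every $\alpha\in H(U)$ we have
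\[\sum_{\Lambda_0\subsetneq\Lambda_1\subsetneq\Lambda_2}\alpha_{\Lambda_1}=(F\alpha)_{\Lambda_0}+\ell\,(F^{-1}\alpha)_{\Lambda_2}.\]
\end{Thm}

\subsection{Two lemmas}
\begin{Lem}\label{Lem:sym}
Over an algebraically closed field, let $X$ be smooth and projective and let $Z$ be reduced of finite type. Let $f_i,g_i:Z\to X$ $(1\le i\le d)$ be morphisms such that $\sum[f_i(y)]=\sum[g_i(y)]$ as zero-cycles for every closed point $y$. Then $\sum f_i^*\alpha=\sum g_i^*\alpha$ for every $\alpha\in H^1(X,\F_p)$.
\end{Lem}
\begin{proof}
Let $T$ be the torsor of class $\alpha$. The contracted product of the ${\rm pr}_i^*T$ is a torsor on $X^d$, equivariant for the symmetric group. The stabilizer of a point $(x_i)$ acts trivially on the fibre, as one sees by choosing equal points of $T$ over equal $x_i$. So the torsor descends to ${\rm Sym}^dX$. By hypothesis, the two maps $Z\to{\rm Sym}^dX$ coincide.
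\end{proof}

For the rest of the proof of Theorem \ref{Thm:ES}, we regard $Y=Y_U$, $X=X_U$ and $Y^*$ as schemes over $S=W(\overline\F_\ell)$, through the place above $\fl$ that defines $F$. Let $A$ be the universal abelian scheme. By (\ref{Eq:Lie}), $\GG=A[\bar\fl^\infty]$ has dimension $1$ and height $n+1$. Let $Z$ be the reduced closed subscheme of the special fibre of $Y$ where $\GG$ has \'etale rank at most $1$.

\begin{Lem}\label{Lem:Lef}
Let $\YY\to Y$ be finite, and \'etale on the generic fibre. If $\kappa\in H^1(\YY,\F_p)$ vanishes on the inverse image of $Z$, then it vanishes on the geometric generic fibre of $\YY$.
\end{Lem}
\begin{proof}
Let $Z_i$ be the reduced locus in the special fibre where the connected part of $\GG$ has height $>i$, so that $Z=Z_{n-1}$. The cusps are ordinary because $\ell$ splits. Hence $Z_1$ is the zero set, in the special fibre of $Y^*$, of a power of the Hasse invariant.

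For $i\ge2$, the coefficient of degree $\ell^i$ in the multiplication by $\ell$ on the formal group of $\GG$ is a section of $\omega_\GG^{\ell^i-1}$ on $Z_{i-1}$ with zero set $Z_i$. The determinant of the Dieudonn\'e bundle of $\GG$ is $\omega_\GG^2\otimes\omega^{-1}$. Comparing the Hodge and conjugate filtrations shows that it is isomorphic to its own $\ell$-th power. So $\omega_\GG^{2(\ell-1)}\cong\omega^{\ell-1}$, and each $Z_i$ is the zero set in $Z_{i-1}$ of a section of a positive power of $\omega$.

Since $\omega$ is ample, suitable powers of these $n-1$ sections lift to sections of one very ample power of $\omega$ on $Y^*$. Let $C\subset Y^*$ be their common zero scheme. Its special fibre has support $Z$. Thus $C$ is proper over $S$ and does not meet the cusps. By proper base change, $\kappa$ vanishes on the inverse image of $C$.

Suppose that $\kappa$ is nonzero on a component of the geometric generic fibre, and let $T$ be the corresponding connected $\F_p$-cover. The inverse image of $C$ in $T$ is a union of $p$ disjoint isomorphic pieces. On the other hand, the normalization of the geometric generic fibre of $Y^*$ in $T$ is irreducible of dimension $n$, with a finite map to projective space. In it, the inverse image of $C$ is that of a linear subspace of codimension at most $n-1$. It is therefore nonempty and connected \cite[Theorem 3.3.3]{Laz}. This is a contradiction.
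\end{proof}

\subsection{Proof of Theorem \ref{Thm:ES}}
The group $\GL(V_{\bar\fl})$ is transitive on the pairs $(\Lambda_0,\Lambda_2)$. So we may assume that $L_{\bar\fl}\subset\Lambda_0\subset\Lambda_2=\ell^{-1}L_{\bar\fl}$. Put $J_i=\Lambda_i/L_{\bar\fl}$. Then $\dim J_i=n-1+i$.

Let $\YY$ be the normalization of $Y$ in the cover of the generic fibre which parametrizes isomorphisms $J_2\cong\GG[\ell]$. By normality, the universal isomorphism extends to a homomorphism $\lambda:J_2\to\GG[\ell](\YY)$.

Over an algebraically closed field of characteristic $\ell$, the group $\GG$ has exactly one connected subgroup of order $\ell^\nu$, namely the kernel of the $\nu$-th power of Frobenius. Hence the projective $Y$-scheme of finite flat subgroups of $\GG[\ell]$ has finite fibres, and so it is finite. Again by normality, each subspace $J\subset J_2$ extends to a finite flat subgroup $\underline J\subset\GG[\ell]$ over $\YY$. The sections $\lambda(v)$, $v\in J$, cover $\underline J$, because they cover its generic fibre. Thus the group of points of $\underline J$ over a geometric point $y$ is $\lambda_y(J)$.

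Let $\nu=\dim J$. Dividing $A$ by $\underline J$ and by its annihilator in $A[\fl^\nu]$ gives a morphism $d_J:\YY\to Y$. On the generic fibre $d_J^*\alpha=\alpha_\Lambda$, where $J=\Lambda/L_{\bar\fl}$.

Let $\Phi$ be the Frobenius morphism of the special fibre of $X$, relative to $\OO/\fl=\F_\ell$. It is bijective on closed points. Let $y$ be a closed point of $\YY$ over $x\in Z$. Then $\lambda_y$ has rank at most one. We distinguish two cases for $J$.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item If $\lambda_y(J)=0$, then $\underline J_y$ is connected, and $d_J(y)=\Phi^{\nu}x$.
\item If $\lambda_y(J)\ne0$, then $\underline J_y$ is the product of a connected group and the unique \'etale subgroup of order $\ell$. Hence $d_J(y)=\Phi^\nu x'$, where $\Phi x'$ is the point obtained by dividing by that \'etale subgroup. The point $x'$ does not depend on $J$.
\end{itemize}
We claim that
\begin{equation}\label{Eq:cycle}
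\sum_{J_0\subsetneq J_1\subsetneq J_2}[\Phi\, d_{J_1}(y)]=[\Phi^2d_{J_0}(y)]+\ell\,[d_{J_2}(y)].
\end{equation}
If $\lambda_y=0$, both sides are $(\ell+1)[\Phi^{n+1}x]$. If $\lambda_y(J_0)\ne0$, both are $(\ell+1)[\Phi^{n+1}x']$. In the remaining case $\lambda_y$ kills exactly one $J_1$, and both sides are $[\Phi^{n+1}x]+\ell[\Phi^{n+1}x']$.

By smooth and proper base change, $H(U)$ equals $H^1(X,\F_p)$ and also the $H^1$ of the special fibre, on which $F$ acts as $\Phi^*$. By (\ref{Eq:cycle}) and Lemma \ref{Lem:sym}, the class
\[\kappa=\sum_{J_1}d_{J_1}^*F\alpha-d_{J_0}^*F^2\alpha-\ell\,d_{J_2}^*\alpha\in H^1(\YY,\F_p)\]
vanishes over $Z$. By Lemma \ref{Lem:Lef}, it vanishes on the geometric generic fibre. Replacing $\alpha$ by $F^{-1}\alpha$ and using (\ref{Eq:open}) gives the theorem. \qed

\medskip
For a prime $r\nmid Np$ we put
\[P_r\alpha=\frac1r\sum_{i\bmod r}\alpha|\uu(i/r),\qquad \uu(i/r)\in G(\Q_r).\]
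On a form of level good at $r$, this operator keeps the terms with $r\mid t$ and removes the others. Let $\varpi$ be the id\`ele equal to $\ell$ at $\fl$ and to $1$ elsewhere.

\begin{Cor}\label{Cor:ES}
For $\alpha\in H(U)$ we have
\[P_\ell\alpha=(F^{-1}\alpha)|\mm(\varpi)+(\ell[\ell])^{-1}\bigl((F\alpha)|\mm(\bar\varpi)-\alpha|\mm(\varpi\bar\varpi)\bigr).\]
\end{Cor}
\begin{proof}
Take $\Lambda_2=\diag(\ell^{-1},1,1)L_{\bar\fl}$ and $\Lambda_0=\diag(1,1,\ell)L_{\bar\fl}$. The intermediate lattices are the $\uu(i/\ell)L_{\bar\fl}$ and $\diag(\ell^{-1},1,\ell)L_{\bar\fl}$. The elements $(h,\det h)$ for $h=\diag(\ell,1,1)$ and $h=\diag(1,1,\ell^{-1})$ are $\mm(\varpi)$ and $\ell^{-1}\mm(\bar\varpi)$. Now divide the relation of Theorem \ref{Thm:ES} by $\ell$.
\end{proof}

\section{Specification of the Galois action}
\label{Sec:5}
Let $U=U(N^j)$. The following lemma is proved in Appendix A.

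\begin{Lem}\label{Lem:Ihara}
Let $\ell\nmid Np$ be split, with $\ell\not\equiv1\bmod p$. If the image of $\alpha\in H(U)$ in $\varinjlim H(U'_\ell U^\ell)$ is fixed by $G(\Q_\ell)$, then $\alpha=0$.
\end{Lem}

We normalize the Artin map $\Art$ of $K$ so that uniformizers go to geometric Frobenius elements. We write $F_\fb$ for the Artin symbol of an ideal $\fb$ prime to $Np$.

\begin{Thm}\label{Thm:Gal}
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item The group $\Gal(\overline K/K)$ acts on $H(U)$ through an abelian quotient unramified outside $Np$.
\item For every positive integer $a$ prime to $Np$, we have $F_{a\OO}=\eta(a)a[a]$ on $H(U)$.
\item There is an $\OO/p$-module structure on $H(U)$ such that $\Art(u)$ acts as $u^{-1}$ for all $u\in(\OO\otimes\Z_p)^\times$.
\end{enumerate}
\end{Thm}
\begin{proof}
(1) The action is unramified outside $Np$ by good reduction. Let $\ell=\fl\bar\fl$ be as in Lemma \ref{Lem:Ihara}. Let $F$ and $F'$ be arbitrary geometric Frobenius elements at $\fl$ and $\bar\fl$. We apply Corollary \ref{Cor:ES} to both primes and subtract. This gives
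\[\beta|\mm(\varpi)=\beta'|\mm(\bar\varpi),\]
where $\beta=(F^{-1}-(\ell[\ell])^{-1}F')\alpha$ and $\beta'=(F'^{-1}-(\ell[\ell])^{-1}F)\alpha$.

This class is fixed by the stabilizers in $G(\Q_\ell)=\SL(V_{\bar\fl})$ of the two lattices
\[\diag(\ell^{-1},1,1)L_{\bar\fl},\qquad\diag(\ell^{-1},\ell^{-1},1)L_{\bar\fl}.\]
Since $V_0\ne0$, the lattices are not homothetic. Their stabilizers are distinct maximal parahoric subgroups with a common Iwahori subgroup, so they generate $G(\Q_\ell)$. Lemma \ref{Lem:Ihara} gives $\beta=0$, that is,
\begin{equation}\label{Eq:FF}
FF'=\ell[\ell]\quad\text{on }H(U).
\end{equation}
Keeping $F'$ fixed, we see that all conjugates of $F$ act in the same way. So $F$ is central in the image of the Galois group. By Chebotarev's theorem, every element acting nontrivially on $\mu_p$ acts on $H(U)$ as such an $F$. These elements generate $\Gal(\overline K/K)$, and (1) follows.

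(2) For a sufficiently high power $M$ of $Np$, the map $\varepsilon(a)=F_{a\OO}(a[a])^{-1}$ is a homomorphism on $(\Z/M\Z)^\times$. By (\ref{Eq:FF}) and Dirichlet's theorem, it is trivial on the classes with $\eta(a)=1$ and $a\not\equiv1\bmod p$. These generate the kernel of $\eta$. If $a\equiv-1\bmod M$, then $F_{a\OO}=[a]=1$, so $\varepsilon(a)=-1$. Hence $\varepsilon=\eta$.

(3) We apply Theorem \ref{Thm:FL} (3) at the primes above $p$. By local class field theory, $(\OO\otimes\Z_p)^\times$ acts through $(\OO/p)^\times$, and so it acts semisimply. Its characters on $H(U)\otimes\F$ have the form $\iota(u)^{-a}\iota(\bar u)^{-b}$ with $a,b\in\{0,1\}$.

Let $x\in\OO$ be prime to $p$ and congruent to $1$ modulo a high power of $N$. Then $F_{x\OO}=\Art(x_p)^{-1}$, and (2) gives $F_{x\OO}F_{\bar x\OO}=\Nm(x)$. Hence $a+b\equiv1\bmod p-1$, so $a+b=1$. Thus $u\mapsto\Art(u)^{-1}$ acts only by the characters $\iota(u)$ and $\iota(\bar u)$, and it extends to an action of the ring $\OO/p$.
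\end{proof}

Since the Galois action is abelian, its elements are $I$-linear. By Theorem \ref{Thm:FL} (2), $\Gal(K^{\rm ab}/K)$ therefore acts $\F$-linearly on
\[\mathcal M=\varinjlim_jH^0(X_{U(N^j),\F},\Omega^1).\]
This action commutes with $\tG(\Q_N)$. Moreover, Corollary \ref{Cor:ES} and Theorem \ref{Thm:Gal} (2) are identities between $I$-linear maps at a finite level, so they hold on $\mathcal M$.

\begin{Cor}\label{Cor:CM}
For $u\in(\OO\otimes\Z_p)^\times$, the element $\Art(u)$ acts on $\mathcal M$ as the scalar $\iota(u)^{-1}$. Moreover,
\[\dim_{\F_p}H(U)=\sum_\iota h^{1,0}(X_U\otimes_{\OO,\iota}\F),\]
where the sum is over the two embeddings $\iota:\OO\to\W$.
\end{Cor}
\begin{proof}
Let $E_0$ be an elliptic curve over $\W$ with complex multiplication by $\OO$, acting on the invariant differential through $\iota$. The $\OO/p$-module $H(E_0)$ is free of rank one. By the theory of complex multiplication, $I$ acts on it by the rule $\Art(u)\mapsto u^{-1}$.

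The ring $\OO/p$ is semisimple. Hence, compatibly with the actions of $I$ and $\OO$, the module $H(U)$ is the image of an idempotent matrix over $\OO/p$ acting on some $H(E_0)^s$. Theorem \ref{Thm:FL} (2) now gives an $\OO$-linear isomorphism
\[H^0(X_{U,\F},\Omega^1)\cong H(U)\otimes_{\OO,\iota}\F .\]
Both assertions follow.
\end{proof}

\section{Singularity of one-forms mod $p$}
\label{Sec:6}
Let $\fb\subset\OO$ be an ideal prime to $Np$, and let $b$ be an id\`ele which generates $\fb$ and is trivial at $Np$. For $\alpha\in\mathcal M$ we put
\[V_\fb\alpha=(F_\fb^{-1}\alpha)|\mm(b).\]

\begin{Prop}\label{Prop:Euler}
Let $\alpha\in\mathcal M$ and let $r\nmid Np$ be a prime. Then
\[P_r\alpha=\begin{cases}V_\fl\alpha+V_{\bar\fl}\alpha-V_{r\OO}\alpha&\text{if }r\OO=\fl\bar\fl,\\ V_{r\OO}\alpha&\text{if $r$ is inert.}\end{cases}\]
\end{Prop}
\begin{proof}
The split case is Corollary \ref{Cor:ES}, because $F_\fl F_{\bar\fl}=r[r]$. Let $r$ be inert. By Theorem \ref{Thm:Gal} (2),
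\[V_{r\OO}\alpha=-r^{-1}\alpha|h_r,\qquad h_r=\diag(r,1,r^{-1})\in\SL_2(\Q_r).\]

Let $U=U(N^j)$ be a level of $\alpha$, and let $g\in\tG(\A_f^{pr})$. Composing (\ref{Eq:j}) with the translation by $g$ gives a morphism $j_g:X_1(M^2)\to X_U$, with $M$ prime to $pr$, such that $j_g^*\alpha$ is $\rho(\alpha|g)$ in the variable $M\tau$. We claim that $T_r\circ j_g^*=0$ on $H(U)$.

Let $\mathcal H\subset H^1(X_1(M^2)_{\overline\Q},\F)$ be the subspace fixed by $\Gal(\overline\Q/K^{\rm ab})$. Let $\mathcal H_1$ and $\mathcal H_2$ be the subspaces of $\mathcal H$ on which $\Art(u)$, $u\in(\OO\otimes\Z_p)^\times$, acts by $\iota(u)^{-1}$ and by $\iota(\bar u)^{-1}$. The morphism $j_g$ is defined over an abelian extension of $K$ unramified above $p$. So Theorem \ref{Thm:Gal} shows that the image of $j_g^*$ lies in $\mathcal H_1\oplus\mathcal H_2$.

The Hecke and diamond operators preserve $\mathcal H_1$ and $\mathcal H_2$. A Frobenius element $\sigma\in\Gal(\overline\Q/\Q)$ at $r$ interchanges them, since $r$ is inert. Up to diamond operators, the classical Eichler--Shimura relation reads $T_r\sigma=\sigma^2+r$. The left side interchanges the two spaces and the right side preserves them. Hence $T_r=0$ on both, which proves the claim.

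By Theorem \ref{Thm:FL} (2), the form $j_g^*\alpha$ of weight two is killed by $T_r$. For a form $h$ of weight two with coefficients $c(i;h)$, the equation $T_rh=0$ says that $c(ri;h)=-r\,c(i/r;\langle r\rangle h)$. This is the same as $P_rh=-r^{-1}h|h_r$, because $h|h_r$ is the pullback of the differential $\langle r\rangle h$ by $\tau\mapsto r^2\tau$.

Thus $\beta=P_r\alpha-V_{r\OO}\alpha$ satisfies $\rho(\beta|g)=0$ for all $g\in\tG(\A_f^{pr})$. By (\ref{Eq:dense}) and Lemma \ref{Lem:inj}, $(\beta|g)^0=0$ for all such $g$. By weak approximation, these $g$ permute the connected components transitively. So $\beta=0$.
\end{proof}

For $\alpha\in\mathcal M$, the coefficient $a_t(\alpha)$ vanishes unless $t\in\Z[1/N]$. If also $p\nmid t$, we write $t=t_1t'$, where $t_1\in\Z[1/N]^\times$ and $t'$ is a positive integer prime to $Np$.

\begin{Prop}\label{Prop:sing}
For $\alpha\in\mathcal M$ and $t=t_1t'$ as above, we have
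\[a_t(\alpha)=\sum_{\Nm(\fb)=t'}a_t(V_\fb\alpha).\]
In particular, $a_t(\alpha)=0$ unless $t'$ is the norm of an ideal.
\end{Prop}
\begin{proof}
Put $c(\fb)=a_t(V_\fb\alpha)$. We have $\uu(y)\mm(b)=\mm(b)\uu(y/b\bar b)$. So the invariance of $\alpha$ under $\uu(\Z_r)$, $r\nmid Np$, gives $c(\fb)=0$ unless $\Nm(\fb)\mid t'$.

Apply Proposition \ref{Prop:Euler} to $F_\fb^{-1}\alpha$ and translate by $\mm(b)$. If $r\Nm(\fb)\mid t'$, we obtain
\[c(\fb)=c(\fb\fl)+c(\fb\bar\fl)-c(\fb r)\quad(r\text{ split}),\qquad c(\fb)=c(\fb r)\quad(r\text{ inert}).\]

Let $r^v$ be the exact power of $r$ dividing $t'$, and let $\fb$ be prime to $r$ with $\Nm(\fb)\mid t'$. For inert $r$, iteration gives $c(\fb)=c(\fb r^{\lceil v/2\rceil})$, which is zero if $v$ is odd. For split $r$, we add the relations for the ideals $\fb\fl^i\bar\fl^k$ with $i+k<v$. The sum telescopes to
\[c(\fb)=\sum_{i+k=v}c(\fb\fl^i\bar\fl^k)-\sum_{i+k=v-1}c(\fb r\fl^i\bar\fl^k),\]
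and the last sum is zero. In both cases $c(\fb)=\sum_{\Nm(\fb')=r^v}c(\fb\fb')$. It remains to treat the primes dividing $t'$ one after another.
\end{proof}

\section{Description by theta series mod $p$}
\label{Sec:7}
Put $\mathcal M^0=\varinjlim_jH^0(X(N^j)_\F,\Omega^1)$. We regard it as a subspace of $\mathcal M$, through extension by zero.

Let $\varphi$ be of some type $(t_0,\fc)$ and have integral values. By Proposition \ref{Prop:Weil}, $\alpha_\varphi$ is a $1$-form on some $X(N^j)_\C$. Its coefficients are
\begin{equation}\label{Eq:coef}
a_t(\alpha_\varphi)(w)=\sum_{t_0\Nm(x)=t}\bar x\,\varphi_x(xw).
\end{equation}
If $p\nmid t$, only elements $x$ prime to $p$ contribute, and so $a_t(\alpha_\varphi)$ is integral. By Lemma \ref{Lem:inj} (2), $\alpha_\varphi$ is defined over $\W$. Let $\Theta\subset\mathcal M^0$ be the span of the reductions of all these series.

\subsection{Truncated forms}
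\begin{Prop}\label{Prop:trunc}
Let $\alpha\in\mathcal M^0$. Suppose that only finitely many $t_1$ occur among the indices $t=t_1t'$ with $a_t(\alpha)\ne0$. Then $\alpha\in\Theta$.
\end{Prop}
\begin{proof}
Let $\fc$ run over integral ideals prime to $Np$ which represent the ideal classes. An ideal $\fb$ prime to $Np$ can be written as $x\fc$ with $x\in\fc^{-1}$ in exactly $|\OO^\times|$ ways. This number is prime to $p$.

For $u\in\OO_N^\times$ put
\[\alpha_u=(\Art(u)\alpha)|\mm(u)^{-1}\in\mathcal M.\]
This is a locally constant function of $u$. Let $\fb=x\fc$. By Artin reciprocity and Corollary \ref{Cor:CM}, we have $F_{x\OO}^{-1}=x^{-1}\Art(x_N)$ on $\mathcal M$. Therefore
\[V_\fb\alpha=x^{-1}(V_\fc\alpha_{x_N})|\mm(x),\]
where $\mm(x)$ is now a rational element. It acts by $(\tau,w)\mapsto(\Nm(x)\tau,xw)$ and multiplies $dq/q$ by $\Nm(x)$. Fix $t_1$ and put $t_0=t_1\Nm(\fc)$. For $t=t_1\Nm(\fb)=t_0\Nm(x)$ we obtain
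\begin{equation}\label{Eq:match}
a_t(V_\fb\alpha)(w)=\bar x\,a_{t_0}(V_\fc\alpha_{x_N})(xw).
\end{equation}

At the primes $r\nmid N$, the level of $V_\fc\alpha_u$ contains $\nn(\mu)$ for all $\mu\in\fc^{-1}L_0\otimes\Z_r$. We lift the finitely many sections $|\OO^\times|^{-1}a_{t_0}(V_\fc\alpha_u)$ to integral theta functions of the same level. This gives a locally constant function on $\OO_N^\times$, which we extend by zero to $K_N$. It defines an element $\varphi(t_1,\fc)$ of type $(t_0,\fc)$ with integral values.

Let $\theta$ be the sum of the $\alpha_{\varphi(t_1,\fc)}$ over all $\fc$ and the finitely many $t_1$ that occur. By Proposition \ref{Prop:sing}, (\ref{Eq:coef}) and (\ref{Eq:match}), the form $\alpha$ and the reduction of $\theta$ have the same coefficients $a_t$ for $p\nmid t$. They are equal by Lemma \ref{Lem:inj} (1).
\end{proof}

\subsection{The primes dividing the level}
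\label{Sub:bad}
From now on we assume that $p\nmid|\SL_2(\Z/N\Z)|$. Let $r\mid N$. Let $C_0=\SL_2(\Z_r)$, and let $C_1$ be its conjugate by a diagonal matrix which has upper unipotent part $\uu(r^{-1}\Z_r)$. These two groups generate $\SL_2(\Q_r)$, and $C=C_0\cap C_1$ is an Iwahori subgroup. Their pro-orders are prime to $p$, so taking invariants is exact on smooth representations over $\W$.

\begin{Lem}\label{Lem:tree}
The space $\Theta$ is stable under $\SL_2(\Q_r)$, and $\Theta^C=\Theta^{C_0}+\Theta^{C_1}$.
\end{Lem}
\begin{proof}
The formulas for the Weil representation involve only powers of $\sqrt r$ and roots of unity of order prime to $p$. So it preserves $\mathcal S=\mathcal S(K_r,\W)$. By Proposition \ref{Prop:Weil}, $\Theta$ is stable and is a quotient of a direct sum of such representations. By exactness, it suffices to show that $\mathcal S^C=\mathcal S^{C_0}+\mathcal S^{C_1}$ for every form $Q=t\Nm$.

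Suppose that $r$ splits. A partial Fourier transform turns the action into the linear action on $\mathcal S(\Q_r^2,\W)$. The lattices stable under $C$ form a chain, and the nonzero orbits of $C$ are the differences of consecutive lattices. So $\mathcal S^C$ is spanned by the characteristic functions of these lattices. Each of them is fixed by $C_0$ or by $C_1$.

Suppose that $K_r$ is a field. After rescaling the variable, we may assume that $v_r(t)=0$, or that $r$ is inert and $v_r(t)=1$. Let $\phi\in\mathcal S^C$. It is supported on $\{Q\in\Z_r\}=\OO_r$. Its Fourier transform is supported on $\{Q\in r^{-1}\Z_r\}$, and in each case the dual of this lattice for $t\Tr(x\bar y)$ contains $\OO_r$. Hence $\phi$ is a multiple of the characteristic function of $\OO_r$.

If $r$ is inert, this function is fixed by $C_0$ when $v_r(t)=0$ and by $C_1$ when $v_r(t)=1$. If $r$ is ramified, the diagonal units act on it by a nontrivial quadratic character, so $\phi=0$.
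\end{proof}

\begin{Thm}\label{Thm:modp}
We have $\mathcal M^0=\Theta$.
\end{Thm}
\begin{proof}
The quotient $\mathcal M^0/\Theta$ is a smooth representation of $\prod_{r\mid N}\SL_2(\Q_r)$. For $y_r\in\Q_r$, the operator $1-\uu(y_r)$ removes all terms with $v_r(t)$ sufficiently large. For a given form, $v_r(t)$ is also bounded below. So by Proposition \ref{Prop:trunc}, every product $\prod_{r\mid N}(1-\uu(y_r))$ kills $\mathcal M^0/\Theta$.

Suppose that the quotient is nonzero. Start from a nonzero element, and apply operators $1-\uu(y_r)$ for distinct primes $r$ as long as a nonzero result is possible. We reach an element $c\ne0$ fixed by $\uu(\Q_r)$ for some $r\mid N$. Its stabilizer in $\SL_2(\Q_r)$ is open and contains $\uu(\Q_r)$, so it is the whole group.

Lift $c$ to forms $\alpha_0$ and $\alpha_1$ fixed by $C_0$ and $C_1$. By Lemma \ref{Lem:tree}, $\alpha_0-\alpha_1=\theta_0-\theta_1$ with $\theta_i\in\Theta^{C_i}$. Then $\alpha_0-\theta_0=\alpha_1-\theta_1$ is a lift of $c$ fixed by $\SL_2(\Q_r)$. Invariance under $\uu(\Q_r)$ forces all its coefficients $a_t$ to vanish. By Lemma \ref{Lem:inj} it is zero, contrary to $c\ne0$.
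\end{proof}

\section{From mod $p$ to mod $p^m$, and torsion}
\label{Sec:8}
\begin{proof}[Proof of Theorem \ref{Thm:theta}]
Let $\alpha\in H^0(X(N)_\F,\Omega^1)$. By Theorem \ref{Thm:modp}, it is the reduction of a sum of theta series on some $X(N^j)$, each defined over $\W$. We average over $\Gamma(N)/\Gamma(N^j)$, whose order is prime to $p$. By Proposition \ref{Prop:Weil} (1), the average of a theta series is a theta series. By Lemma \ref{Lem:inj} (2), it belongs to $H^0(X(N),\Omega^1)$.

So the reductions of theta series in $H^0(X(N),\Omega^1)$ span $H^0(X(N)_\F,\Omega^1)$. Consider the exact sequence
\[0\to H^0(X(N),\Omega^1)/p^m\to H^0(X(N)_{\W/p^m},\Omega^1)\to H^1(X(N),\Omega^1)[p^m]\to0.\]
The last term vanishes for $m=1$, and hence for all $m$. By Nakayama's lemma, the free module $H^0(X(N),\Omega^1)$ has a basis of theta series. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:tors}]
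Let $U=U(N)$. Theorem \ref{Thm:theta} applies to every component of $X_U$ and to both embeddings $\iota$. So $h^{1,0}(X_U\otimes_{\OO,\iota}\F)=h^{1,0}(X_{U,\C})$ for both $\iota$. Corollary \ref{Cor:CM} gives
\[\dim_{\F_p}H(U)=2h^{1,0}(X_{U,\C})=b_1(X_U(\C)).\]
On each component, the dimension of $H^1$ with coefficients in $\F_p$ is at least $b_1$. Hence equality holds on each component. By (\ref{Eq:open}),
\[\dim{\rm Hom}(\Gamma(N),\F_p)=b_1(X(N)(\C))\le{\rm rank}\,H_1(\Gamma(N),\Z).\]
Thus the finitely generated group $H_1(\Gamma(N),\Z)$ has no $p$-torsion. If $\Gamma\supset\Gamma(N)$ has index prime to $p$, the transfer embeds $H_1(\Gamma,\Z_{(p)})$ in $H_1(\Gamma(N),\Z_{(p)})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Pic}]
The preceding proof shows that $H_1(X(N)(\C),\Z)$ has no $p$-torsion. Its torsion subgroup is dual to that of the N\'eron--Severi group. We have $h^{1,0}(X(N)_\F)=b_1/2$, and then Theorem \ref{Thm:FL} (1) gives $h^{0,1}(X(N)_\F)=b_1/2$. This is also the dimension of the Picard scheme, which is therefore smooth.
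\end{proof}

\section{Appendix A: Classes fixed by $G(\Q_\ell)$}
We prove Lemma \ref{Lem:Ihara}, using two known results.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item A topological central extension of $\SL_{n+1}(\Q_\ell)$ by $\F_p$ splits if $\Q_\ell$ contains no primitive $p$-th root of unity (Moore \cite{Mo}).
\item The group $G$ is simply connected and isotropic over $\Q$, and its rank at $\{\infty,\ell\}$ is at least two. So its congruence kernel for $\{\infty,\ell\}$ is central (Raghunathan \cite{Rag}) and has order at most two (Prasad--Rapinchuk \cite{PR}).
\end{itemize}

\begin{proof}[Proof of Lemma \ref{Lem:Ihara}]
We may treat each component separately, so we consider the restriction of $\alpha$ to $\Gamma\backslash\B$, where $\Gamma=G(\Q)\cap U$. Let $\Delta$ be the group of elements of $G(\Q)$ which lie in $U$ outside $\ell$. By strong approximation,
\[\widetilde Y=\Delta\backslash(\B\times G(\Q_\ell))\]
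is the inverse limit of the connected covers of $\Gamma\backslash\B$ of $\ell$-power level. In particular it is connected.

Let $T$ be the pullback to $\widetilde Y$ of the torsor $\alpha$. By hypothesis, every element of $G(\Q_\ell)$ lifts to an automorphism of $T$. These lifts form a central extension of $G(\Q_\ell)$ by $\F_p$. It is split over $\SL_{n+1}(\Z_\ell)$, because $T$ comes from $\Gamma\backslash\B$. This splitting agrees with each of its conjugates on an open pro-$\ell$ subgroup, so it makes the extension a topological one.

As $\ell\not\equiv1\bmod p$, the extension splits. The two splittings agree on $\SL_{n+1}(\Z_\ell)$, since this group is perfect. Thus $T$ descends to a $\Delta$-equivariant torsor on $\B$. In other words, $\alpha:\Gamma\to\F_p$ extends to a homomorphism $\Delta\to\F_p$.

Since $p$ is odd, this homomorphism factors through the congruence completion $\prod_{r\ne\ell}(U_r\cap G(\Q_r))$ of $\Delta$. For $r\mid N$, the factor at $r$ is a pro-$r$ group. For $r\nmid N$ it is $\SU(L_r)$, which is topologically perfect because $r$ is odd and $n+1\ge3$. So the homomorphism is zero.
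\end{proof}

\section{Appendix B: The transformation formula}
\begin{proof}[Proof of Proposition \ref{Prop:Weil}]
We follow Shimura \cite{Sh} and identify $\alpha_\varphi$ with a gradient of a Riemann theta series. Give $V$ the alternating form $\psi=t\Tr(\delta^{-1}\langle\,,\rangle)$. In suitable coordinates $\zeta=(s_1,s,s_2)$ on (\ref{Eq:Lie}), the vector $v=ye+\mu+x_0f$ becomes
\[\pi_z(v)=\bigl(y-x_0\tau,\ \mu-x_0w,\ \bar y-\bar x_0\tau-\delta^{-1}\langle w,\mu\rangle\bigr).\]
Here $(s_1,s)$ are coordinates on the first summand of (\ref{Eq:Lie}). Put
\[\theta_\varphi(z,\zeta)=\sum_{x\in K}\varphi_x(xw+s)\,\e\bigl(t(\Nm(x)\tau+\bar xs_1+xs_2)\bigr).\]

By direct substitution, $\theta_\varphi(z,\zeta+\pi_z(v))$ is the product of $\theta_{v\varphi}(z,\zeta)$ and the exponential of an affine function of $\zeta$ which does not depend on $\varphi$. For $v=ye$, $\mu$ and $x_0f$, the function $(v\varphi)_x(s)$ is respectively
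\[\e(t\Tr(\bar xy))\varphi_x(s),\quad \e\bigl(-t\delta^{-1}(\langle s,\mu\rangle+\tfrac12\langle\mu,\mu\rangle)\bigr)\varphi_x(s+\mu),\quad \varphi_{x+x_0}(s).\]
These formulas make $\mathcal S_t$ the irreducible representation of the finite adelic Heisenberg group of $(V,\psi)$.

Choose a symplectic basis of $V_0$ over $\Q$. There are a fixed quadratic form $Q_0$ and a fixed period matrix $Z_0$ such that the elements of $\mathcal T_t$ are the series
\[\e(Q_0(s))\sum_{\xi\in\Q^{n-1}}c(\xi)\,\e(\tfrac12Z_0[\xi]+\xi\cdot s),\qquad c\in\mathcal S(\A_f^{n-1}).\]
Inserting this, we find that $\e(-Q_0(s))\theta_\varphi$ is a Riemann theta series in the summation variables $(x,\xi)$. Its elliptic variable comes from $\zeta$ by a block triangular linear change, whose determinant does not depend on $z$. By the quasi-periodicity above, its period matrix is that of $\pi_z$.

The factor $\e(-Q_0(s))$ does not change the gradient at $\zeta=0$. By the classical transformation formula \cite{Ig}, this gradient transforms as a section of
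\[(\det\Lie_z^\vee)^{1/2}\otimes\Lie_z^\vee,\]
while $\varphi$ transforms by the Weil representation. The metaplectic cover splits over $G(\A)$, compatibly with $G(\Q)$ \cite[\S3.1]{GR}. The local splittings are unique, as the local groups are perfect.

By (\ref{Eq:Lie}), $(\det\Lie_z^\vee)^{1/2}=\C z$ as a $G(\mathbb R)$-equivariant bundle. So the gradient with respect to $(s_1,s)$ is a section of
\[\C z\otimes\bigl((V\otimes_K\C)/\C z\bigr)^\vee=\Omega^1_\B ,\]
where $ds_1$ and $ds$ correspond to $d\tau$ and $dw$. This section is $t\alpha_\varphi$, which proves the equivariance in (1).

It remains to see that an invariant holomorphic $1$-form extends to $X_U^0(\C)$. At each cusp, the terms with $t<0$ vanish, because negative line bundles on an abelian variety have no sections. The coefficient $a_0$ is constant, and
\[b_0(w+\mu)-b_0(w)=2\pi i\,a_0\,\delta^{-1}\langle dw,\mu\rangle\]
for $\mu$ in a lattice. So $b_0$ is affine in $w$, and the left side is complex linear in $\mu$. The right side is antilinear. Hence $a_0=0$, and the form is regular along the boundary. This proves (1).

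Assertion (2) follows from the orthogonal decomposition $V=(Ke\oplus Kf)\oplus V_0$. In the situation of (3), let $r\nmid N$. The lattice $\fc^{-1}L_r$ is self-dual for $\psi$, and by the three formulas above it fixes $\varphi$. In the local Heisenberg representation, the vectors fixed by a self-dual lattice form a line. The group $\SU(L_r)$ preserves this line, and it acts trivially on it because it is topologically perfect.
\end{proof}

\end{document}
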